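# Sharp $(s,2t)$-Furstenberg estimates in $\mathbb R^n$ for $s$ near $1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $(s,2t)$-Furstenberg set in $\mathbb R^n$, $n\ge3$, has Hausdorff dimension at least $s+2t$ whenever $0<t\le 1-15\sqrt{1-s}$. The bound is sharp. This proves the Furstenberg conjecture of Wang and Wu in $\mathbb R^3$ for each $t<1$ and an explicit interval of exponents $s$ ending at $1$. The main step is a structure theorem: tubes with many transverse triple intersections must fill a neighbourhood of a plane. The only deep input is the planar Furstenberg theorem of Ren and Wang.

## 1. Introduction

### 1.1. The problem

Fix $n\ge3$. A *segment* is a closed line segment of length at least $1$ in $B(0,10)\subset\mathbb R^n$. For $0<a\le b$, an *$(a,b)$-plank* is the set of points within $a$ of a $2$-plane and within $b$ of a line in that plane.

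Let $s,t\in(0,1]$. We call $E\subset\mathbb R^n$ an *$(s,2t)$-Furstenberg set* if there are a Borel probability measure $\mu$ on segments and a constant $K$ such that
$$\mu\{\ell:\ell\subset P\}\le K(ab)^t\quad\text{for every $(a,b)$-plank }P,\tag{1.1}$$
and $\dim_H(E\cap\ell)\ge s$ for $\mu$-almost every $\ell$.

In $\mathbb R^3$, (1.1) is the measure form of the $t$-Frostman Convex Wolff Axiom of Wang and Wu [WW]. They conjectured, in discretized form, the lower bound $\min\{s+2t,\,2s+t,\,2+s\}$. This equals $s+2t$ when $t\le s$.

The $(1,2t)$-Furstenberg sets of Craig [Cr] are a special case. He uses lines $\{(p+zv,z)\}$ and assumes $\mu(V)\le K|V|^{t/2}$ for convex sets $V\subset\mathbb R^4$ of parameters $(p,v)$. The lines whose parts $0\le z\le1$ lie in a convex body $P$ form such a set $V$. If $V$ is nonempty, the slices of $P$ at heights $0$ and $1$ have area at most $3|P|$. Hence $|V|\le9|P|^2$, and (1.1) follows.

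### 1.2. Previous results

**The case $s=1$.** Craig [Cr] proved that a lower bound for the quasi-Assouad dimension of sticky $(1,2t)$-Furstenberg sets in $\mathbb R^3$ passes to all $(1,2t)$-Furstenberg sets. More follows from the Kakeya theorem of Wang and Zahl [WZ2]; see also [GWZ]. A random sample of $\delta^{-2t}$ tubes satisfies their hypotheses, and this gives the sharp bound $\dim_HE\ge1+2t$ in $\mathbb R^3$. We regard that case as known.

**The case $s<1$.** The sharp bound $s+2t$ is known for $2t\le s$ [LS, HSY]. Generic projection and the theorem of Ren and Wang [RW] give $\min\{s+2t,\frac32s+t,s+1\}$, which is less than $2$. The Wang–Zahl theorem gives $s+2t$ minus an error that tends to zero as $s\to1$. Even the Kakeya maximal conjecture in its convex Wolff form, applied directly, would give only $s+2t-2(1-s)$.

To my knowledge, the bound $s+2t$ was not known for any pair with $s<1$ and $2t>s$.

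### 1.3. New results

**Theorem 1.** *Let $n\ge3$ and $0<t\le1-15\sqrt{1-s}$. Every $(s,2t)$-Furstenberg set $E\subset\mathbb R^n$ satisfies*
$$\dim_HE\ge s+2t.$$
*Equality is attained for every such $n,s,t$.*

Throughout, $\delta$ is dyadic. A *$(\delta,s,C)$-set* is a nonempty set $Y$ of dyadic $\delta$-cubes with at most $Cr^s\#Y$ members in any dyadic $r$-cube, $r\ge\delta$. An *$(s,\eta)$-shading* of a segment is a $(\delta,s,\delta^{-\eta})$-set of cubes meeting its $\delta$-neighbourhood.

**Theorem 2.** *Let $0<t<1-15\sqrt{1-s}$ and $\varepsilon>0$. There is $\eta>0$ such that the following holds for small $\delta$. Let $\mathcal L$ be a finite family of segments, repetitions allowed, with at most $\delta^{-\eta}(ab/\delta^2)^t$ members in any $(a,b)$-plank with $a\ge\delta$. If each $\ell\in\mathcal L$ has an $(s,\eta)$-shading $Y(\ell)$, then*
$$\#\bigcup_{\ell}Y(\ell)\ge\delta^\varepsilon\sum_\ell\#Y(\ell).$$

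This proves the Furstenberg conjectures of [WW] in the following range. For $n\ge4$ they assume the polynomial Wolff axiom. In this range the convex axiom suffices.

**Corollary 3.** *Let $0<(n-1)\tau\le2-30\sqrt{1-s}$ and $\varepsilon>0$. There is $\eta>0$ such that the following holds for small $\delta$. Let $\mathbb T$ be a nonempty finite set of $\delta$-neighbourhoods of segments, with at most $\delta^{-\eta}|U|^\tau\#\mathbb T$ members in any convex set $U\subset\mathbb R^n$. If each segment has an $(s,\eta)$-shading, then the union of the shadings has at least $\delta^{\varepsilon-s-(n-1)\tau}$ cubes.*

These results come from a structure theorem whose finite form is as follows. It is an analogue, for tubes, of the fact that a triply ruled surface is a plane.

**Theorem 4.** *For $0<\eta\le1/49$ there is $\gamma>0$ such that the following holds for small $\delta$. Let $\mathcal L$ be a nonempty finite set of segments. Suppose that at least $\delta^{\eta-1}\#\mathcal L$ dyadic $\delta$-cubes each meet three members of $\mathcal L$ with pairwise angles at least $\delta^\gamma$. Then, for some $a\ge\delta$, the $a$-neighbourhood of some $2$-plane contains at least $\delta^{15\sqrt\eta}\,a\,\delta^{-2}$ members of $\mathcal L$.*

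We do not reach the full conjectured range $t\le s$, and the constant $15$ is not optimized. The proofs use neither the Kakeya theorem nor the sticky Kakeya theorem, so they also give a new proof of the known case $s=1$.

### 1.4. Method and credit

Consider three lines through a typical point, and the plane spanned by two of them. For each length we form the thinnest box in which this plane can be treated as constant along all three lines. After rescaling the box to a cube, either the lines are not coplanar, or the plane visibly turns along one of them.

These rescalings do not change the *horizontal* directions of the lines. We can therefore fix those directions once, to accuracy $\delta^c$, at a total cost $\delta^{O(c)}$. With the directions fixed, the planar theorem shows that each rescaled box is almost full over a short range of scales (Section 4). Section 5 adds up these gains.

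Several ideas are borrowed.

- Planes and grains go back to Katz, Łaba and Tao [KLT].
- The use of three directions to force flatness comes from Guth and Katz [GK] and Guth [G2].
- Fixing directions is the device of Guth's proof of the multilinear Kakeya inequality [G1].
- Applying radial projections to the slopes of grains is an idea of Wang and Zahl [WZ1].
- Lemma 3.2 adapts the bootstrapping of Orponen, Shmerkin and Wang [OSW].
- The bookkeeping uses Hrushovski's coarse dimension [Hr]; see also [BB, §2].

## 2. A limiting entropy

We argue by contradiction from a sequence of finite configurations at scales $\delta_k\to0$. Passing to a limit removes the need for repeated pigeonholing.

Encode the $k$th configuration by a fixed number of finite subsets of Euclidean spaces. Regard $\mathbb R$ as a first-order structure with $+,\times,<,\exp,\lfloor\cdot\rfloor$, predicates for these sets, a constant for each real number, and a constant $\delta$ interpreted as $\delta_k$. Enlarge the language so that, for every formula $\varphi(A,B)$, the counting function $B\mapsto\#\{A:\varphi(A,B)\}$ is definable. Give it a special value on infinite sets.

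Let $\mathbb K$ be an $\aleph_0$-saturated elementary extension of a nonprincipal ultraproduct of these structures. We use two properties.

- *Transfer.* A first-order statement true for all large $k$ is true in $\mathbb K$.
- *Saturation.* A family of sets definable from one finite tuple has a common point if each finite subfamily does.

All tuples are finite. Exponents of $\delta$ are always ordinary real numbers. Write $X\lessapprox Y$ if $X\le\delta^{-\gamma}Y$ for every real $\gamma>0$, and $X\approx Y$ if also $Y\lessapprox X$. A vector $y$ is *tame* if $|y|\lessapprox1$. An identity holds *to precision $u$* if its error is $\lessapprox\delta^u$.

For a nonempty definable set $Z$ with a cardinality $\#Z\in\mathbb K$, let $\dim Z$ be the standard part of $\log\#Z/\log(1/\delta)$. For tuples $A,B$ put
$$H(A\mid B)=\inf\{\dim Z:\ A\in Z,\ Z\text{ definable from }B\}.$$
Every tuple used below has $H(A)<\infty$. A *copy of $A$ over $B$* is a tuple satisfying the same formulas with parameters $B$.

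**Lemma 2.1.**

1. *$H(A\mid B)$ depends only on the formulas satisfied by $(A,B)$. Moreover, $H(A\mid B,C)\le H(A\mid B)$ and*
$$H(A,B\mid C)=H(A\mid B,C)+H(B\mid C).$$
2. *If $Z$ is definable from $B$, then some $A\in Z$ has $H(A\mid B)=\dim Z$.*
3. *Given $A,B,C$, there is a copy $A^*$ of $A$ over $B$ with $H(A^*\mid B,C)=H(A\mid B)$.*

*Proof.* Invariance follows from the definability of counting, and monotonicity is clear.

For the chain rule, suppress $C$. Suppose that $B\in Z'$, that $A\in Z_B$, and that $\#Z_B\le\delta^{-\alpha}$. Then $(A,B)$ lies in
$$\{(A',B'):B'\in Z',\ A'\in Z_{B'},\ \#Z_{B'}\le\delta^{-\alpha}\},$$
which has dimension at most $\alpha+\dim Z'$. Conversely, suppose that $(A,B)\in Z$ and $\alpha<H(A\mid B)$. Then $B$ lies in the set of $B'$ whose fibre in $Z$ has at least $\delta^{-\alpha}$ elements. This set has dimension at most $\dim Z-\alpha$.

A set cannot be covered by finitely many sets of smaller dimension. Saturation therefore gives a point of $Z$ outside all $B$-definable sets of smaller dimension, proving (2). It also gives a point in every $B$-definable set containing $A$ and outside every $(B,C)$-definable set of dimension less than $H(A\mid B)$, proving (3). ∎

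Put $I(A;B\mid C)=H(A\mid C)-H(A\mid B,C)$. By (1), the basic Shannon identities and inequalities hold for $H$ and $I$. We call $A,B$ *independent over $C$* if $I(A;B\mid C)=0$. Part (3) provides independent copies.

We say that *$B$ determines $A$* if $H(A\mid B)=0$. In that case $H(\,\cdot\mid B,C)\le H(\,\cdot\mid A,C)$. Everything below may be done over a *base*, meaning a tuple included in every conditioning and fixed by every copy.

Let $[y]_u$ be $y$ rounded down, coordinatewise, to the dyadic grid with mesh in $[\delta^u,2\delta^u)$. If $y=y'$ to precision $u$, then $[y]_u$ and $[y']_u$ determine each other. For tame $y\in\mathbb K^d$, the function $u\mapsto H([y]_u\mid B)$ is nondecreasing, $d$-Lipschitz, and zero at $0$. By the chain rule, $H([y]_u\mid B,[y']_v)$ is continuous in $(u,v)$ for tame $y,y'$.

**Lemma 2.2.** *Let $y$ be tame and definable from $(\omega,B)$. Suppose $r$ is the largest number such that $B$ determines $[y]_r$. Let $\omega^*$ be an independent copy of $\omega$ over $(B,[y]_r)$, with corresponding value $y^*$. Then $|y-y^*|\approx\delta^r$. If $r=0$, an independent copy over $B$ suffices.*

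*Proof.* The upper bound is clear. If $|y-y^*|\le\delta^u$ for some $u>r$, then independence gives $H([y^*]_u\mid B)=H([y^*]_u\mid B,\omega)=0$. This contradicts the choice of $r$. ∎

## 3. Two planar lemmas

A *dyadic $\delta$-tube* is the union of the lines whose pairs (slope, intercept) lie in a given dyadic $\delta$-square. We use the following case of [RW, Theorem 4.1], also stated as [OS, Theorem 1.1].

**Theorem (Ren–Wang).** *Let $\alpha,\beta\in(0,1]$ and $\varepsilon>0$. There is $\eta>0$ such that the following holds for small $\delta$. Let $\mathcal P$ be a $(\delta,\alpha,\delta^{-\eta})$-set of squares in $[0,1)^2$. For each $p\in\mathcal P$, let $\mathcal T(p)$ consist of $M$ dyadic $\delta$-tubes meeting $p$, with slopes in $[0,1)$, whose parameter squares form a $(\delta,\beta,\delta^{-\eta})$-set. Then*
$$\#\bigcup_p\mathcal T(p)\ge M\delta^{\varepsilon-\min\{\alpha,(\alpha+\beta)/2\}}.$$

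**Lemma 3.1.** *For $\alpha,\beta\in(0,1]$ and $\varepsilon>0$ there is $\eta>0$ with the following property, over any base. Let $P\in\mathbb K^2$ and $m\in\mathbb K$ be tame, and let $\Lambda=(m,P_2-mP_1)$ be the line through $P$ of slope $m$. Suppose that $h>0$ and that, for $0\le u\le h$,*
$$H([P]_u)\ge\alpha u-\eta h,\qquad H([m]_u\mid[P]_h)\ge\beta u-\eta h.$$
*Then $I([\Lambda]_h;[P]_h)\ge(\min\{\alpha,\frac{\alpha+\beta}2\}-\varepsilon)h$.*

*Proof.* Replace $\delta$ by a dyadic number comparable to $\delta^h$, so that $h=1$. Tame integers have entropy zero. After an integer shear and translation we may therefore assume $m\in[0,1)$ and $P\in[0,1)^2$. Write $p=[P]_1$ and $T=[\Lambda]_1$.

Fix $\gamma>0$ and a finite $\gamma$-net $U$ of $[0,1]$ containing $0$. Intersecting finitely many definable sets gives a definable set $Z\ni(p,T)$ of incident square–tube pairs with these properties, for all $u\in U$:

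- At most $\delta^{-H(T)-\gamma}$ tubes occur.
- At most $\delta^{-H(p\mid[P]_u)-\gamma}$ of the squares have a given value of $[P]_u$.
- Each square is paired with at most $\delta^{-H(T\mid p,[m]_u)-\gamma}$ tubes having a given value of $[m]_u$.

Also $\#Z\ge\delta^{-H(p,T)+\gamma}$. By the bounds for $u=0$, at least $\delta^{-H(p)+3\gamma}$ squares are each paired with at least $M=\lceil\delta^{-H(T\mid p)+3\gamma}\rceil$ tubes. Keep these squares, and $M$ tubes for each.

By the hypotheses and the chain rule, the resulting sets satisfy the two non-concentration conditions with constant $\delta^{-\eta-O(\gamma)}$. For small $\eta$ and $\gamma$, the Ren–Wang theorem and transfer give
$$H(T)+\gamma\ge H(T\mid p)-3\gamma+\min\{\alpha,\tfrac{\alpha+\beta}2\}-\varepsilon.$$
Let $\gamma\to0$. ∎

**Lemma 3.2.** *Let $(a,b)\in\mathbb K^2$ be tame and definable from $\omega$. Suppose that $H([a]_u)\ge\alpha u$ for all small $u$, where $\alpha\in(0,1]$. Then one of the following holds.*

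(i) *There are tame $\tau,\beta$ with $H(\tau,\beta)=0$ such that $b=\tau a+\beta$ to some positive precision.*

(ii) *There is a copy $\omega'$ of $\omega$ with $|a'-a|\approx1$ such that $m=(b'-b)/(a'-a)$ satisfies*
$$H([m]_u\mid\omega)\ge\alpha u-o(h)\quad\text{uniformly for }0\le u\le h,$$
*along some sequence $h\to0$.*

*Proof.* By saturation, it suffices to obtain the conclusion for any copy of $\omega$. Take independent copies $\omega_1,\omega_2$. Lemma 2.2 gives $|a_1-a_2|\approx1$, so the line $\Lambda=(m,\beta)$ through $(a_1,b_1)$ and $(a_2,b_2)$ is tame. Put
$$\phi_i(u)=H([m]_u\mid\omega_i)=H([\Lambda]_u\mid\omega_i).$$
Independence gives
$$I([\Lambda]_h;\omega_2)\le I([\Lambda]_h;\omega_2\mid\omega_1)\le\phi_1(h),\tag{3.1}$$
and likewise with the indices exchanged. Let $\lambda=\min_i\liminf_{u\to0}\phi_i(u)/u$.

Suppose $\lambda>0$, and take $0<\lambda'<\min(\lambda,\alpha)$. Lemma 3.1 at the point $(a_2,b_2)$, together with (3.1), gives $\phi_1(h)\ge(\alpha+\lambda')h/2$ for small $h$. The same holds for $\phi_2$. Thus $\lambda\ge(\alpha+\min(\lambda,\alpha))/2$. Hence $\lambda\ge\alpha$, and (ii) holds.

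Now suppose $\lambda=0$, say $\phi_1(h)=o(h)$ along a sequence. Take a copy $\omega_3$ independent of $(\omega_1,\omega_2)$, and put $d=b_3-ma_3-\beta$.

If $|d|\approx1$, let $m'$ be the slope from $(a_3,b_3)$ to $(a_2,b_2)$. Then $m'-m=d/(a_3-a_2)$ and $|a_3-a_2|\approx1$. So $(\omega_3,[\Lambda]_h,[m']_u)$ determines $[a_2]_u$ for $u\le h$. By independence and (3.1),
$$H([m']_u\mid\omega_3)\ge H([a_2]_u\mid[\Lambda]_h)\ge\alpha u-\phi_1(h).$$
This is (ii) for the pair $(\omega_3,\omega_2)$.

Otherwise $|d|\le\delta^c$ for some $c>0$. Let $\omega_4$ be an independent copy of $\omega_3$ over $\Lambda$. Then $H(\omega_3,\omega_4\mid\Lambda)=2H(\omega)$. So $\omega_3,\omega_4$ are independent of each other and jointly independent of $\Lambda$. Their two points lie within $\delta^c$ of $\Lambda$, and $|a_3-a_4|\approx1$, so they determine $[\Lambda]_c$. Hence $H([\Lambda]_c)=0$, which gives (i). ∎

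## 4. The local estimate

Write points of $\mathbb K^n$ as $(\xi,z)\in\mathbb K^2\times\mathbb K^{n-2}$. A *tripod of precision $c$* is a tuple $\omega=(x,\ell_1,\ell_2,\ell_3)$ such that:

- $x=(\xi,z)$ is tame, and each $\ell_i$ is a line at distance $\lessapprox\delta^c$ from $x$;
- $\ell_i$ has direction $(e_i,q_i)$, with $|e_i|=1$ and $q_i$ tame;
- $|e_i\wedge e_j|\approx1$ for $i\ne j$.

Its *slope* is the tame $(n-2)\times2$ matrix $N$ with $Ne_1=q_1$ and $Ne_2=q_2$. For $0\le u\le c$ put
$$\sigma_i(u)=H([\xi]_u\mid\ell_i),\qquad\mathcal E(u)=\sum_{i=1}^3\bigl(u-\sigma_i(u)\bigr).$$
Given $\ell_i$, the tuples $[x]_u$, $[\xi]_u$ and $[\xi\cdot e_i]_u$ determine each other. Thus each $\sigma_i$ is $1$-Lipschitz, and each summand of $\mathcal E$ is nondecreasing.

**Proposition 4.1.** *Let $\omega$ be a tripod of precision $c>0$, and let $0<\kappa<1$. Assume:*

1. *each $[e_i]_c$ is definable from the base;*
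2. *$\mathcal E(u)\le\kappa u$ for $0\le u\le c$;*
3. *either $|Ne_3-q_3|\approx1$, or there is $i$ such that $H([N]_u\mid\ell_i)>0$ for all $u>0$.*

*Then $H([x]_\varepsilon)\ge(3-5\kappa)\varepsilon$ for all sufficiently small $\varepsilon>0$.*

*Proof.* Hypothesis (3) holds for one of the $n-2$ vertical coordinates. Keep only that coordinate of $z$ and $q_i$, and that row of $N$. We continue to condition on the original lines $\ell_i$.

**Step 1: non-coplanar lines.** Suppose $|Ne_3-q_3|\approx1$. Fix $0<\rho<\varepsilon<c$ and let $C=[q_1,q_2,q_3]_\rho$. The vectors $([e_i]_c,[q_i]_\rho)$ have determinant $\approx1$ in absolute value. Let $x_1,x_2,x_3$ be the coordinates of $x$ in this basis.

If $h\le\rho$ and $u+h\le c$, then $(\ell_i,[x]_u,C)$ determines $[x_j]_{u+h}$ for both $j\ne i$. Applying the chain rule to the three coordinates gives
$$H([x]_{u+h}\mid[x]_u,C)\ge\sum_iH([x]_{u+h}\mid\ell_i,[x]_u,C).$$
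Summing over a partition of $[0,\varepsilon]$ yields $H([x]_\varepsilon)\ge\sum_i(\sigma_i(\varepsilon)-3\rho)$. Let $\rho\to0$ to finish this case.

In the remaining case we may decrease $c$ so that $Ne_i=q_i$ to precision $c$ for all three indices. The indices now play symmetric roles. Identities in the rest of the proof are understood to precision $c$, or to precision $c-u$ after division by $\delta^u$. No finer precision is used.

**Step 2: a second point on one line.** Let $e_i^\perp$ be $e_i$ rotated by $90^\circ$ anticlockwise. For each $i$, apply Lemma 3.2 over $\ell_i$, with $\alpha=1-\kappa$, to
$$\theta_i=(\xi\cdot e_i,\ Ne_i^\perp).$$

*Case A: alternative (ii) holds for some $i$.* Relabel so that $i=1$, and let $\omega'$ be the resulting copy over $\ell_1$.

*Case B: alternative (i) holds for every $i$,* with coefficients $\tau_i,\beta_i$. Decrease $c$ so that these relations hold to precision $c$. Some $|\tau_i|\approx1$, since otherwise each $\ell_i$ would determine $N$ to a positive precision, contrary to (3). The identity
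$$2\tau_i=(\tau_i+\tau_j)+(\tau_i+\tau_k)-(\tau_j+\tau_k)$$
lets us relabel so that $|\tau_1+\tau_2|\approx1$. This is where three lines are needed. Let $\omega'$ be an independent copy of $\omega$ over $(\ell_1,\tau_1,\beta_1)$.

In both cases, use coordinates $\xi=a[e_1]_c+y[e_2]_c$, and put $q=q_1$ and $b=q_2$. Along $\ell_1$, the coordinate $y$ is constant and $z=p+qa$. Let
$$L=(y,p,q),$$
read off from $\ell_1$ at $a=0$. Similarly,
$$\ell_2\text{ determines }[a,\ b,\ z-by]_c.\tag{4.1}$$

Primes refer to $\omega'$. We have $L'=L$ and $|a'-a|\approx1$. Put $m=(b'-b)/(a'-a)$ and $\chi=e_1\wedge e_2$. Then
$$\begin{aligned}\xi\cdot e_1&=a+(e_1\cdot e_2)y,& b&=\chi Ne_1^\perp+(e_1\cdot e_2)q,\\ \xi\cdot e_2&=y+(e_1\cdot e_2)a,& q&=-\chi Ne_2^\perp+(e_1\cdot e_2)b.\end{aligned}$$
By the first row, $m$ is $\chi$ times the slope from $\theta_1$ to $\theta_1'$. In Case A it follows that, along a sequence $h\to0$,
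$$H([m]_k\mid\omega)\ge(1-\kappa)k-o(h)\qquad(0\le k\le h).\tag{4.2}$$
In Case B put $\tau=-\chi\tau_2$. Then $m=\chi\tau_1$, and the second row gives
$$\ell_2\text{ determines }[\tau,\ q-\tau y]_c,\qquad|m-\tau|\approx1.\tag{4.3}$$
In Case A put $\tau=0$.

**Step 3: notation for the scales.** Fix $0<\rho<\varepsilon<c$. For $0\le u\le\varepsilon$ define
$$\Theta=([a']_\varepsilon,[b',a,b,\tau]_\rho),\qquad J(u)=I(\Theta;[L]_u),\qquad\Psi(u)=H([y,z]_u\mid[a]_\varepsilon).$$
Both functions are nondecreasing and Lipschitz, and $\Psi'\le2$ almost everywhere. Also
$$J(\varepsilon)\le I([a']_\varepsilon;\ell_1)+4\rho\le\varepsilon-\sigma_1(\varepsilon)+4\rho.\tag{4.4}$$
Suppose $C$ consists of $[L]_u$, a subtuple $\Theta_0$ of $\Theta$, and data determined by $(\Theta_0,[L]_{u+h})$. Two applications of the chain rule give
$$I(\Theta;[L]_{u+h}\mid C)\le J(u+h)-J(u).\tag{4.5}$$

Put $\nu=(1-\sigma_2')+\kappa+J'\ge0$. Call $u\in(0,\varepsilon)$ *smooth* if $(\ell_2,[\xi]_u)$ determines $[q]_u$, and *rough* otherwise.

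**Step 4: smooth scales.** We claim that
$$2-\Psi'(u)\le2\nu(u)\quad\text{for almost every smooth }u.\tag{4.6}$$
Fix a smooth $u$ at which $\Psi,J,\sigma_2$ are differentiable. Let $h\to0$, along the sequence in (4.2) in Case A. We may assume $h<\min(\rho,\varepsilon-u)$. Write $[L]_u=(y_0,p_0,q_0)$ and
$$(Y,P,Q)=\delta^{-u}(L-[L]_u),\qquad f=P+aQ-bY,\qquad g=Q-mY.$$
The corresponding quantity $f'=P+a'Q-b'Y$ satisfies
$$f'-f=(a'-a)g.\tag{4.7}$$

Let $C=([L]_u,[a,b,\tau]_\rho,[f]_h)$. In Case B, also include $[Q-\tau Y]_h$ in $C$.

The pair $(\ell_2,[\xi]_u)$ determines $C$. Indeed, it determines $[L]_u$ by smoothness and $p=z-qa$. It determines the other entries by (4.1), (4.3) and the identity
$$\delta^uf=(z-by)-p_0-q_0a+by_0.$$
Consequently, for $0\le k\le h$,
$$H([Y]_k\mid C,[a]_\varepsilon)\ge H([y]_{u+k}\mid\ell_2,[\xi]_u)=\sigma_2(u+k)-\sigma_2(u)\ge\sigma_2'(u)k-o(h).\tag{4.8}$$

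Next we show that
$$H([g]_h\mid C,\Theta)\ge\bigl(\sigma_2'(u)-\kappa-J'(u)\bigr)h-o(h).\tag{4.9}$$

In Case B, $g=(Q-\tau Y)+(\tau-m)Y$. By (4.3), the left side of (4.9) equals $H([Y]_h\mid C,\Theta)$. Now use (4.8) and (4.5).

In Case A we may assume $\sigma_2'(u)>0$. Apply Lemma 3.1 over $C$ to the point $(Y,Q)$ and the slope $m$. Its hypotheses follow from (4.8) and (4.2), because $\omega$ determines $C,Y,Q$. Since $\Theta$ determines $[m]_h$, we obtain
$$\begin{aligned}(\sigma_2'(u)-\kappa)h-o(h)&\le I([m,g]_h;[Y,Q]_h\mid C)\\&\le I(\Theta;[L]_{u+h}\mid C)+H([g]_h\mid C,\Theta).\end{aligned}$$
Now (4.5) gives (4.9).

Let $D=([L]_u,[a]_\varepsilon,[b]_\rho)$, and let $D'$ be its counterpart for $\omega'$. By invariance and (4.7),
$$H([f]_h\mid D)=H([f']_h\mid D')\ge H([f']_h\mid C,\Theta)=H([g]_h\mid C,\Theta).$$
We have $z=p_0+q_0a+\delta^u(f+bY)$. Thus $D$ determines $[y,z]_u$, and over $D$ the tuples $[y,z]_{u+h}$ and $[Y,f]_h$ determine each other. Hence
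$$\Psi(u+h)-\Psi(u)\ge H([f]_h\mid D)+H([Y]_h\mid D,[f]_h).$$
Bound the first term by (4.9) and the second by (4.8). This gives $\Psi'(u)\ge2\sigma_2'(u)-\kappa-J'(u)$, which proves (4.6).

**Step 5: rough scales.** Let $u$ be rough. Let $r=r(u)<u$ be the largest number such that $(\ell_2,[\xi]_u)$ determines $[q]_r$. We claim that
$$\int_r^u(2-\Psi')\le\int_r^u\nu.\tag{4.10}$$
In this step put $h=u-r$, $(Y,P,Q)=\delta^{-r}(L-[L]_r)$ and $C=([L]_r,[y]_u)$.

The pair $(\ell_2,[\xi]_u)$ determines $[x]_u$ and $[L]_r$. Take an independent copy $\omega^*$ over $(\ell_2,[x]_u,[L]_r)$. Lemma 2.2 and $|x-x^*|\lessapprox\delta^u$ give
$$|q-q^*|\approx\delta^r,\qquad|(p-p^*)+a(q-q^*)|\lessapprox\delta^u.$$
Thus $\ell_1$ and $[P^*,Q^*]_k$ determine $[a]_k$ for $k\le h$. Also, $\ell_1$ determines $C^*$. Therefore
$$H([P,Q]_k\mid C)=H([P^*,Q^*]_k\mid C^*)\ge H([a]_k\mid\ell_1)=\sigma_1(k)\ge(1-\kappa)k.$$
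Moreover $H([a]_k\mid C,[P,Q]_h)\ge\sigma_1(k)$, since $\ell_1$ determines the conditioning.

Apply Lemma 3.1 over $C$ to the point $(Q,P)$ and the slope $-a$. It gives
$$(1-\kappa)h\le I([a]_\varepsilon;[L]_u\mid C)+H([P+aQ]_h\mid C,[a]_\varepsilon).$$
The first term is unchanged when $a$ is replaced by $a'$. By (4.5), it is at most $J(u)-J(r)$. The second term equals $H([z]_u\mid C,[a]_\varepsilon)$. Hence
$$H([z]_u\mid[y]_u,[z]_r,[a]_\varepsilon)\ge(1-\kappa)h-(J(u)-J(r)).$$
Since $(\ell_2,[\xi]_r)$ determines $[y,z]_r$ and $[a]_\varepsilon$, we also have
$$H([y]_u\mid[y,z]_r,[a]_\varepsilon)\ge\sigma_2(u)-\sigma_2(r).$$
The two left sides add up to $\Psi(u)-\Psi(r)$. This proves (4.10).

**Step 6: summation.** Each interval $(r(u),u)$ consists of rough scales. These intervals also cover the set $R$ of rough scales. Indeed, if $u_0$ is rough, continuity gives $u_1<u_0<u_2<\varepsilon$ with $H([q]_{u_1}\mid\ell_2,[\xi]_{u_2})>0$. Then $u_2$ is rough and $r(u_2)<u_0$.

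Every compact subset of $R$ has a finite subcover by these intervals with overlap at most $2$. Both integrands in (4.10) are nonnegative, so $\int_R(2-\Psi')\le2\int_R\nu$. Combining this with (4.6), (4.4) and hypothesis (2) gives
$$2\varepsilon-\Psi(\varepsilon)\le2\bigl(\varepsilon-\sigma_2(\varepsilon)+\kappa\varepsilon+J(\varepsilon)\bigr)\le4\kappa\varepsilon+8\rho.$$
Finally,
$$H([x]_\varepsilon)\ge H([a]_\varepsilon)+\Psi(\varepsilon)\ge(3-5\kappa)\varepsilon-8\rho.$$
Let $\rho\to0$. ∎

## 5. The structure theorem

**Theorem 5.1.** *Let $0<\eta\le1/49$. Let $x\in\mathbb K^n$ be tame, and let $\ell_1,\ell_2,\ell_3$ be lines at distance $\lessapprox\delta$ from $x$, with pairwise angles $\approx1$. Suppose that $H([x]_1\mid\ell_i)\ge1-\eta$ for each $i$.*

*Then there are $w\in[0,1]$ and a $2$-plane $\Pi$ such that every tame point of $\ell_1$ is at distance $\lessapprox\delta^w$ from $\Pi$, and*
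$$H(\ell_1\mid\Pi)\ge2-w-14.8\sqrt\eta.$$

*Proof.* Each pair of directions spans a $2$-dimensional subspace, which has a standard part in the real Grassmannian. Choose real orthonormal coordinates so that projection to the first two coordinates is injective on these three standard parts. Then $\omega=(x,\ell_1,\ell_2,\ell_3)$ is a tripod of precision $1$.

Add $[e_1,e_2,e_3]_c$ to the base. This lowers each $\sigma_i(1)$ by at most $6c$. For small $c>0$ we therefore have
$$\mathcal E(1)\le3.2\,\eta.$$
It suffices to prove the conclusion over the enlarged base. All definitions below refer to that base.

**Step 1: boxes.** For $v\in[0,1]$, let $\overline W(v)$ be the largest $w\in[0,1]$ such that
$$|Ne_3-q_3|\lessapprox\delta^w\quad\text{and}\quad H([N]_w\mid\ell_i,[\xi]_v)=0\ \text{ for }i=1,2,3.$$
These conditions are closed in $(v,w)$ and become weaker as $v$ increases. So $\overline W$ is nondecreasing and right-continuous.

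Let $v_0$ be the least $v$ with $v+\overline W(v)\ge1$. Set $W=\overline W$ on $[0,v_0)$ and $W(v_0)=1-v_0$. Then $W$ is nondecreasing and $W\le\overline W$.

Let $A(\zeta)=z+N(\zeta-\xi)$. For $v\le v_0$ and $w=W(v)$, define
$$B(v)=\bigl([\xi]_v,\ [N]_w,\ [A([\xi]_v)]_{v+w}\bigr).$$
This tuple describes a box of width $\delta^v$ and thickness $\delta^{v+w}$ around $x$. The central plane of the box is the graph of
$$A_v(\zeta)=[A([\xi]_v)]_{v+w}+[N]_w(\zeta-[\xi]_v),$$
and
$$|A_v(\zeta)-A(\zeta)|\lessapprox\delta^w(\delta^v+|\zeta-\xi|).\tag{5.1}$$
The boxes have three properties.

**(B1)** *For each $i$, the pair $(\ell_i,[\xi]_v)$ determines $B(v)$.* It determines $[N]_w$ by definition. Let $(\xi^\circ,z^\circ)\in\ell_i$ have $\xi^\circ$ nearest to $[\xi]_v$. Since $|Ne_i-q_i|\lessapprox\delta^w$ and $v+w\le1$, we have $A([\xi]_v)=z^\circ+[N]_w([\xi]_v-\xi^\circ)$ to precision $v+w$.

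**(B2)** *If $v\le v'$, then $B(v')$ determines $B(v)$.* Apply (5.1) at $v'$ with $\zeta=[\xi]_v$.

**(B3)** *If $v<v_0$, then either $|Ne_3-q_3|\approx\delta^w$, or there is $i$ with $H([N]_{w+u}\mid\ell_i,[\xi]_v)>0$ for all $u>0$.* This follows from the maximality of $w=\overline W(v)<1$.

Define the deficit
$$D(v)=3v+W(v)-H(B(v)).$$
For $v<v'\le v_0$ write $w=W(v)$, $w'=W(v')$, $\Delta v=v'-v$ and $\Delta W=w'-w$.

**Step 2: an estimate for arbitrary increments.** This step controls the jumps of $W$. We claim that
$$D(v')-D(v)\le3\Delta v+\mathcal E(v+\Delta W)-\mathcal E(v).\tag{5.2}$$
If $w'=w$, this follows from (B2).

Suppose $w'>w$. Then $|Ne_k-q_k|\lessapprox\delta^{w'}$ for every $k$, so the second alternative of (B3) holds for some $i$. Take an independent copy $\omega^*$ over $(\ell_i,B(v))$. By (B1) and Lemma 2.2, $|N-N^*|\approx\delta^w$. On the other hand, $|(N-N^*)e_i|\lessapprox\delta^{w'}$. Fix $j\ne i$. Since $|e_i\wedge e_j|\approx1$, it follows that
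$$\bigl|[N^*]_{w'}e_j-q_j\bigr|\approx\delta^w.$$

Both $x$ and $x^*$ lie on $\ell_i$ to precision $1$, and $|\xi-\xi^*|\lessapprox\delta^v$. Hence $A^*(\xi)=z$ to precision $v+w'$. By (5.1),
$$|A^*_{v'}(\xi)-z|\lessapprox\delta^{v+w'}.$$
Thus $\ell_j$ moves away from the graph of $A^*_{v'}$ at rate $\approx\delta^w$, while $x$ is at distance $\lessapprox\delta^{v+w'}$ from that graph. So $\ell_j$ and $B^*(v')$ determine $[\xi]_{v+\Delta W}$. Using invariance and (B1),
$$\begin{aligned}H(B(v')\mid B(v))&=H(B^*(v')\mid B(v))\\&\ge H(B^*(v')\mid\ell_j,[\xi]_v)\ge\sigma_j(v+\Delta W)-\sigma_j(v).\end{aligned}$$
This proves (5.2).

**Step 3: an estimate at good scales.** Put $\kappa=1.4\sqrt\eta$ and
$$G=\{v\in[0,1]:\mathcal E(v+u)-\mathcal E(v)\le\kappa u\text{ for }0\le u\le1-v\}.$$
This set is closed. Since $\mathcal E$ is nondecreasing, the rising sun lemma gives $|[0,1]\setminus G|\le\mathcal E(1)/\kappa$.

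Let $v\in G$ with $v<v_0$. We claim that, for all $v'>v$ sufficiently close to $v$,
$$D(v')-D(v)\le5\kappa(\Delta v+\Delta W).\tag{5.3}$$
Work over $B(v)$ and apply the affine map
$$(\zeta,Z)\longmapsto\Bigl(\frac{\zeta-[\xi]_v}{\delta^v},\ \frac{Z-A_v(\zeta)}{\delta^{v+w}}\Bigr).$$
The image of $\omega$ is a tripod of precision $1-v-w>0$. It has the *same* vectors $e_i$, and its slope is $\delta^{-w}(N-[N]_w)$. By (B1), its function $\mathcal E$ is $u\mapsto\mathcal E(v+u)-\mathcal E(v)$. Property (B3) gives hypothesis (3) of Proposition 4.1.

Apply that proposition with precision $\min(c,1-v-w)$. The image $\tilde x$ of $x$ satisfies
$$H([\tilde x]_\varepsilon\mid B(v))\ge(3-5\kappa)\varepsilon$$
for small $\varepsilon$. By right-continuity of $W$, we may take $\varepsilon=\Delta v+\Delta W$.

We have $z=A_{v'}(\xi)$ to precision $v+w+\varepsilon$, and $A_{v'}-A_v$ has slope $\lessapprox\delta^w$. Hence $B(v')$ and $[\xi]_{v+\varepsilon}$ determine $[\tilde x]_\varepsilon$. Since $v+\varepsilon=v'+\Delta W$ and $\xi$ has two coordinates,
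$$H(B(v')\mid B(v))+2\Delta W\ge(3-5\kappa)(\Delta v+\Delta W).$$
This is (5.3).

**Step 4: adding the increments.** Put
$$\Phi(v)=D(v)-5\kappa(v+W(v))-3\,|[0,v]\setminus G|.$$
For $v\in G$ and $v<v'\le v_0$, (5.2) gives
$$\Phi(v')-\Phi(v)\le3\,|[v,v']\cap G|.\tag{5.4}$$
Let $G'=(G\cap[0,v_0])\cup\{v_0\}$ and $v_1=\min G'$. By (5.2), $\Phi(v_1)\le\Phi(0)+\mathcal E(1)$. Set
$$v_*=\sup\{v\in G':\Phi(v)\le\Phi(v_1)\}.$$
Then $v_*\in G'$, and (5.4) gives $\Phi(v_*)\le\Phi(v_1)$.

Suppose $v_*<v_0$. If $G'$ accumulates at $v_*$ from the right, then (5.3) contradicts the definition of $v_*$. Otherwise (5.4), applied from $v_*$ to the next point of $G'$, gives a contradiction. Thus $v_*=v_0$, and
$$D(v_0)-D(0)\le R:=5\kappa+3\mathcal E(1)/\kappa+\mathcal E(1).$$
Since $W(v_0)=1-v_0$, this says
$$H(B(v_0)\mid B(0))\ge1+2v_0-W(0)-R.\tag{5.5}$$

**Step 5: counting lines.** The lines $\ell_1,\ell_2$ together determine $[\xi]_1$. By (B1),
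$$H(\ell_1\mid B(v_0))\ge H(\ell_1\mid\ell_2,[\xi]_{v_0})\ge\sigma_2(1)-\sigma_2(v_0)\ge1-v_0-\mathcal E(1).$$
By (B1), (B2) and $\sigma_1(v_0)\le v_0$,
$$\begin{aligned}H(\ell_1\mid B(0))+v_0&\ge H(\ell_1,[\xi]_{v_0}\mid B(0))\\&=H(B(v_0)\mid B(0))+H(\ell_1\mid B(v_0)).\end{aligned}$$
Combining these with (5.5) gives $H(\ell_1\mid B(0))\ge2-W(0)-R-\mathcal E(1)$. Since $\sqrt\eta\le1/7$,
$$R+\mathcal E(1)\le\Bigl(7+\frac{9.6}{1.4}+\frac{6.4}{7}\Bigr)\sqrt\eta<14.8\sqrt\eta.$$
Take $w=W(0)$ and let $\Pi$ be the graph of $A_0$. The distance assertion follows from (5.1) and $Ne_1=q_1$. ∎

## 6. Proofs of the main results

We identify each dyadic cube with its lower corner.

### Proof of Theorem 4

Take a sequence of counterexamples with $\gamma,\delta\to0$, and pass to $\mathbb K$. Let $\mathcal Q$ be the set of cubes in the hypothesis. Choose $x\in\mathcal Q$ with $H(x)=\dim\mathcal Q$, and let $\ell_1,\ell_2,\ell_3$ be three transverse segments meeting it. Then
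$$H(x\mid\ell_i)\ge\dim\mathcal Q-\dim\mathcal L\ge1-\eta.$$
Apply Theorem 5.1 to their lines, and put $a=\delta^{w-0.1\sqrt\eta}$. The segments within $a$ of $\Pi$ form a $\Pi$-definable set containing $\ell_1$. This set has dimension at least $2-w-14.8\sqrt\eta$, so it has more than $\delta^{15\sqrt\eta}a\delta^{-2}$ members. By transfer, this contradicts the choice of counterexamples. ∎

### Proof of Theorem 2

Fix $\eta_0>1-s$ with $t<1-15\sqrt{\eta_0}$. In particular $0<\eta_0<1/49$. Take a sequence of counterexamples with $\eta,\delta\to0$, label repeated segments, and pass to $\mathbb K$.

Choose $(\ell,x)$ in $Z=\{(\ell,x):x\in Y(\ell)\}$ with $H(\ell,x)=\dim Z$. The failure of the conclusion gives $H(\ell\mid x)\ge\varepsilon$. Also $H(x\mid\ell)=\dim Y(\ell)$, since otherwise Lemma 2.1(2) would give an element of $Z$ with larger entropy. The shading condition and the chain rule now yield
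$$H([x]_u\mid\ell)\ge su\qquad(0\le u\le1).\tag{6.1}$$

After permuting coordinates, write the line of $\ell$ as $\{(y,p+yv):y\in\mathbb K\}$, where $\lambda=(p,v)$ has size $O(1)$. The plank hypothesis with $a=b=O(\delta)$ shows that $[\lambda]_1$ determines $\ell$. Hence the largest $r$ such that $x$ determines $[\lambda]_r$ satisfies $r<1$.

Let $\ell_1=\ell,\ell_2,\ell_3$ be mutually independent copies over $(x,[\lambda]_r)$. By Lemma 2.2, $|\lambda_i-\lambda_j|\approx\delta^r$ for $i\ne j$. All three lines pass within $O(\delta)$ of $x$, so $|v_i-v_j|\approx\delta^r$.

Work over $[\lambda]_r=(p_0,v_0)$ and apply the map
$$S(y,X)=\bigl(y,\ \delta^{-r}(X-p_0-yv_0)\bigr).$$
The image lines have coefficients $O(1)$ and pairwise angles $\approx1$. They pass within $O(\delta^{1-r})$ of $Sx$. Since $S$ preserves the first coordinate, (6.1) gives
$$H([Sx]_{1-r}\mid\ell_i)\ge s(1-r).$$
Apply Theorem 5.1 with $\delta^{1-r}$ in place of $\delta$. In the original normalization, we obtain $w$ and $\Pi$ with
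$$H(\ell\mid\Pi,[\lambda]_r)\ge(1-r)(2-w-15\sqrt{\eta_0}).\tag{6.2}$$

Fix $\gamma>0$ and put $d=\delta^{(1-r)w-\gamma}$. Let $\mathcal L'$ consist of the members of $\mathcal L$ that have this value of $[\lambda]_r$ and whose images under $S$ lie within $d$ of $\Pi$. This set contains $\ell$ and is definable from $(\Pi,[\lambda]_r)$.

The images lie in a ball of radius $O(1)$. They are therefore within $O(d)$ of a plane $\Pi'$ containing $S\ell$. Since $S\ell$ has slope $O(1)$, distance to $\Pi'$ can be measured, up to a constant, inside the hyperplanes $y=\text{const}$. On these hyperplanes $S^{-1}$ contracts by $\delta^r$.

Hence $\mathcal L'$ lies in an $(a,b)$-plank with $a=O(\delta^rd)$ and $b=O(\delta^{r-\gamma})$. The plank hypothesis gives
$$H(\ell\mid\Pi,[\lambda]_r)\le t(1-r)(2-w)+2\gamma.$$
Compare with (6.2) and let $\gamma\to0$. We get
$$1-t\le(1-t)(2-w)\le15\sqrt{\eta_0},$$
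contrary to the choice of $\eta_0$. ∎

### From measures to finite families

**Lemma 6.1.** *Let $0<t\le1-15\sqrt{1-s}$ and $\varepsilon>0$. There is $\eta>0$ such that the following holds for small $\delta$. Suppose that $\mu$ satisfies (1.1) with $K=\delta^{-\eta}$ for all $a\ge\delta$. Suppose also that $\mu$-almost every segment has an $(s,\eta)$-shading contained in a set of cubes $\mathcal Q$. Then $\#\mathcal Q\ge\delta^{\varepsilon-s-2t}$.*

*Proof.* Decreasing $t$ slightly preserves the hypothesis, so we may assume $t<1-15\sqrt{1-s}$. Draw $\lceil\delta^{-2t}\rceil$ segments independently from $\mu$.

Planks with $b>100$ need not be tested, as all segments lie in $B(0,10)$. By taking nets of the parameters, choose $\delta^{-O(1)}$ test planks such that the part in $B(0,10)$ of each remaining plank lies in a test plank of comparable widths.

A test plank contains $O(\delta^{-\eta}(ab/\delta^2)^t)$ sampled segments in expectation. By Chernoff's inequality, it contains more than $\delta^{-2\eta}(ab/\delta^2)^t$ with probability at most $2^{-\delta^{-\eta}}$. So some sample satisfies the hypotheses of Theorem 2 with $3\eta$ in place of $\eta$.

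Each shading has at least $\delta^{\eta-s}$ cubes. Apply Theorem 2 with $\varepsilon/2$, taking $\eta$ small. ∎

### Proof of Corollary 3

If a segment lies in an $(a,b)$-plank with $a\ge\delta$, its $\delta$-neighbourhood lies in a convex set, depending only on the plank, of volume $O(a^{n-2}b)$. Moreover $a^{n-2}b\le(ab)^{(n-1)/2}$. Apply Lemma 6.1 to the uniform measure on the segments, with $t=(n-1)\tau/2$. ∎

### Proof of Theorem 1

Suppose that $\dim_HE<\alpha<s+2t$. Choose $s'<s$ and $0<t'<t$ with $t'\le1-15\sqrt{1-s'}$ and $\alpha<s'+2t'$.

There are families $\mathcal Q_k$ of closed dyadic $2^{-k}$-cubes, with unions $E_k$, such that $\sum_k2^{-k\alpha}\#\mathcal Q_k<\infty$ and each point of $E$ lies in infinitely many $E_k$. Let
$$\mathcal L_k=\{\ell:\mathcal H^{s'}_\infty(\ell\cap E_k)\ge k^{-2}\}.$$
These sets are Borel, by upper semicontinuity of Hausdorff content on compact sets.

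For almost every $\ell$ we have $\mathcal H^{s'}_\infty(\ell\cap E)>0$, and so $\sum_k\mathcal H^{s'}_\infty(\ell\cap E_k)=\infty$. Such an $\ell$ lies in infinitely many $\mathcal L_k$. By the Borel–Cantelli lemma, $\mu(\mathcal L_k)\ge k^{-2}$ for infinitely many $k$.

Take such a $k$ and put $\delta=2^{-k}$. The discrete Frostman lemma [FO, Appendix A] states that a set of $s'$-dimensional Hausdorff content at least $\lambda$ contains $\gtrsim\lambda\delta^{-s'}$ points, with $O((r/\delta)^{s'})$ of them in each ball of radius $r\ge\delta$. Thus each $\ell\in\mathcal L_k$ meets a $(\delta,s',O(k^2))$-set of cubes from $\mathcal Q_k$.

Apply Lemma 6.1 to the normalized restriction of $\mu$ to $\mathcal L_k$. For any $\varepsilon>0$ and all large such $k$, it gives $\#\mathcal Q_k\ge2^{k(s'+2t'-\varepsilon)}$. This contradicts $\#\mathcal Q_k=O(2^{k\alpha})$ and proves the lower bound.

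For sharpness, let $A,F\subset[0,1]$ be Ahlfors regular sets of dimensions $t$ and $s$. Let $\nu$ be the natural probability measure on $A$. The set
$$E=A\times A\times F\subset\mathbb R^3\subset\mathbb R^n$$
has dimension $s+2t$. Choose the segment $\{p\}\times[0,1]$ with $p$ distributed according to $\nu\times\nu$. It meets $E$ in a set of dimension $s$. The points $p$ whose segments lie in a given $(a,b)$-plank are contained in an $O(a)\times O(b)$ rectangle. By Fubini's theorem, that rectangle has measure $O(a^tb^t)$. So (1.1) holds. ∎

## References

[BB] M. Bays and E. Breuillard, *Projective geometries arising from Elekes–Szabó problems*, Ann. Sci. Éc. Norm. Supér. 54 (2021).

[Cr] S. Craig, *The quasi-Assouad dimension of $(1,2t)$-Furstenberg sets in $\mathbb R^3$ is extremized by sticky sets*, arXiv:2510.06462.

[FO] K. Fässler and T. Orponen, *On restricted families of projections in $\mathbb R^3$*, Proc. London Math. Soc. 109 (2014).

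[G1] L. Guth, *A short proof of the multilinear Kakeya inequality*, Math. Proc. Cambridge Philos. Soc. 158 (2015).

[G2] L. Guth, *Degree reduction and graininess for Kakeya-type sets in $\mathbb R^3$*, Rev. Mat. Iberoam. 32 (2016).

[GK] L. Guth and N. H. Katz, *Algebraic methods in discrete analogs of the Kakeya problem*, Adv. Math. 225 (2010).

[GWZ] L. Guth, H. Wang and J. Zahl, *A streamlined proof of the Kakeya set conjecture in $\mathbb R^3$*, arXiv:2601.14411.

[HSY] K. Héra, P. Shmerkin and A. Yavicoli, *An improved bound for the dimension of $(\alpha,2\alpha)$-Furstenberg sets*, Rev. Mat. Iberoam. 38 (2022).

[Hr] E. Hrushovski, *On pseudo-finite dimensions*, Notre Dame J. Form. Log. 54 (2013).

[KLT] N. H. Katz, I. Łaba and T. Tao, *An improved bound on the Minkowski dimension of Besicovitch sets in $\mathbb R^3$*, Ann. of Math. 152 (2000).

[LS] N. Lutz and D. M. Stull, *Bounding the dimension of points on a line*, Inform. and Comput. 275 (2020).

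[OS] T. Orponen and P. Shmerkin, *Furstenberg-type estimates under mild non-concentration assumptions*, arXiv:2603.19171.

[OSW] T. Orponen, P. Shmerkin and H. Wang, *Kaufman and Falconer estimates for radial projections and a continuum version of Beck's theorem*, Geom. Funct. Anal. 34 (2024).

[RW] K. Ren and H. Wang, *Furstenberg sets estimate in the plane*, arXiv:2308.08819.

[WW] H. Wang and S. Wu, *Restriction estimates using decoupling theorems and two-ends Furstenberg inequalities*, arXiv:2411.08871.

[WZ1] H. Wang and J. Zahl, *Sticky Kakeya sets and the sticky Kakeya conjecture*, J. Amer. Math. Soc. 39 (2026).

[WZ2] H. Wang and J. Zahl, *Volume estimates for unions of convex sets, and the Kakeya set conjecture in three dimensions*, arXiv:2502.17655.
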